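\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\DD}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\ca}{\mathcal A}
\newcommand{\cd}{\mathcal D}
\newcommand{\cn}{\mathcal N}
\newcommand{\co}{\mathcal O}
\newcommand{\ft}{\mathfrak t}
\newcommand{\ee}{\mathbf e}
\newcommand{\mgbar}{\overline{M}_g}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\diag}{\operatorname{diag}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\begin{document}

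\title[Semiampleness of $12\lambda-D$]{Semiampleness of $12\lambda-D$ on the perfect cone compactification of $\ca_g$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The nef cone of the perfect cone compactification of $\ca_g$ is spanned by the Hodge class $\lambda$ and the class $12\lambda-D$, where $D$ is the boundary. The first class defines the map to the Satake compactification. By work of Shepherd-Barron the second is semiample in positive characteristic, and in characteristic zero when $g\le 11$.

We prove that $12\lambda-D$ is semiample in characteristic zero for every $g$, and we determine the fibres of the resulting contraction. It follows that Siegel cusp forms of slope $12$ have no common zero, and that $12\lambda-\delta_0$ is semiample on the moduli space of stable curves of every genus. We end with some examples.
\end{abstract}

\maketitle

\section{Introduction}

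This paper concerns the perfect cone compactification $X_g$ of the moduli space $\ca_g$ of principally polarized complex abelian varieties. The boundary of $X_g$ is an irreducible divisor $D$. Sections of $k\lambda-mD$ are Siegel modular forms of weight $k$ that vanish to order $m$ at infinity. Shepherd-Barron proved that $a\lambda-D$ is nef if and only if $a\ge 12$, and ample if and only if $a>12$ \cite{sb:perfect}. Thus the nef cone has two edges, spanned by $\lambda$ and by
$$L:=12\lambda-D.$$

It is natural to ask whether $L$ is semiample, so that the second edge also comes from a compactification of moduli. When $g\le 11$ the basepoint-free theorem gives the answer. When $g\ge 12$ the canonical class is positive on the curves that have to be contracted, and that theorem does not apply. In characteristic zero there is then a real possibility of failure. For example, the relative dualizing sheaf of the universal stable curve of genus at least three is nef and big, and it is semiample in every positive characteristic, but it is not semiample in characteristic zero \cite{keel}.

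We show that $L$ is semiample for all $g$. The morphism it defines forgets the moduli of the elliptic factors of a possibly degenerate principally polarized abelian variety, and forgets nothing else.

The starting point is the relation $12\lambda=D$ in genus one, given by the discriminant $\Delta$. This trivializes $L$ on each subvariety that is to be contracted. The difficulty is to pass from the subvariety to a neighborhood of it. We do this with a change of coordinates on Siegel space, built from the Eisenstein series $E_2$. It makes the action of $\SL_2(\ZZ)^s$ linear in the directions normal to a product of $s$ elliptic curves, and it extends across the toroidal boundary.

\subsection{Overview and Outline of the Paper}

Section~\ref{defs} recalls the construction of $X_g$. In Section~\ref{factors} we define the elliptic factors of a point of $X_g$ and use them to partition $X_g$ into compact connected sets $F(P)$.

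The main result is Theorem~\ref{mainthm}. It is stated in Section~\ref{statement} together with its corollaries, and its proof has three parts. Section~\ref{big} shows that $L$ is big on every subvariety whose general point has no elliptic factor. Section~\ref{nbhd} describes a neighborhood of $F(P)$. The description shows that $F(P)$ can be contracted analytically and that $L$ is torsion near it. In Section~\ref{proof} we glue the local contractions and show that $L$ descends to an ample class.

Section~\ref{examples} works out the contraction in genus two, and at a general point of its exceptional locus in any genus.

\subsection{Previous Work}

Weissauer used theta constants with rational characteristics to show that, for every $\epsilon>0$, the cusp forms of slope at most $12+\epsilon$ have no common zero \cite{weissauer}. Nef cones of toroidal compactifications were found by Hulek for $g\le3$ \cite{hulek} and by Hulek and Sankaran for $g=4$ \cite{hulek-sankaran}. The nef cone of $X_g$ for all $g$ is due to Shepherd-Barron \cite{sb:perfect}.

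The closest work to ours is \cite{sb:exceptional}. There Shepherd-Barron identifies the exceptional locus of $L$ with the closure of $\ca_1\times\ca_{g-1}$. He obtains semiampleness in positive characteristic, by Keel's theorem \cite{keel}, and in characteristic zero for $g\le 11$. To our knowledge the case $g\ge12$ in characteristic zero has remained open. Proposition~\ref{bigprop} below is his result on the exceptional locus. We include a proof, based on Weissauer's forms, to keep the argument self-contained.

The use of $E_2$ to split the Hodge filtration of an elliptic curve is classical \cite[Appendix 1]{katz}, as is its use in correcting the Taylor coefficients of Jacobi forms. Section~\ref{nbhd} applies that splitting to several elliptic factors at once.

\subsection{Conventions and Notation}

We work over $\CC$. The varieties and divisors in question are defined over $\QQ$ \cite{faltings-chai}, so semiampleness over $\CC$ implies semiampleness over every field of characteristic zero. Divisor classes have rational coefficients, and integers multiplying them are assumed to be sufficiently divisible.

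Let $\Lambda=\ZZ^{2g}$ have symplectic basis $e_1,\dots,e_g,f_1,\dots,f_g$, and identify $\ZZ^g$ with the span of the $e_i$. Put $\Gamma=\Sp(\Lambda)$, and let $\Gamma(4)$ be the principal congruence subgroup of level four. A point $\tau$ of Siegel space $\HH_g$ is identified with the span of the columns of $\binom{\tau}{1}$ in $\Lambda_\CC$. The usual factor of automorphy is $j(\gamma,\tau)$, and $(f|_k\gamma)(\tau)=j(\gamma,\tau)^{-k}f(\gamma\tau)$.

We write $\Sym_g$ for symmetric $g\times g$ matrices, and we put $\ee(x)=\exp(2\pi i x)$, $\langle T,\tau\rangle=\operatorname{tr}(T\tau)$ and $T[v]=v^tTv$. A holomorphic function $\sum c(T)\ee(\langle T,\tau\rangle)$ on $\HH_g/\Sym_g(\ZZ)$ has {\em order at least $m$} if $T[v]\ge m$ whenever $c(T)\ne0$ and $0\neq v\in\ZZ^g$. The {\em slope} of a cusp form is its weight divided by its order.

\section{The Perfect Cone Compactification}

\subsection{Definitions and Basic Properties}\label{defs}

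The construction is that of \cite{amrt}. We describe its points by nilpotent orbits, as in \cite{kato-usui}.

\subsubsection{Cones and Pairs}

Regard $\Sym_g(\RR)$ as the subalgebra of $\mathfrak{sp}(\Lambda_\RR)$ that acts by $\exp(B)\tau=\tau+B$. For $v\in\Lambda$ let $N_v$ be the infinitesimal transvection along $v$, normalized so that $N_v=vv^t$ when $v\in\ZZ^g$.

\begin{defn}
A {\em standard perfect cone} is either the zero cone or the cone generated by the $N_v$, where $v$ runs over the minimal vectors of a positive definite rational form on $\ZZ^g$. A {\em perfect cone} is a $\Gamma$-conjugate of a standard one.
\end{defn}

The perfect cones form a fan. Its support contains every rational element of $\mathfrak{sp}(\Lambda_\RR)$ that has square zero and is positive semidefinite. For a perfect cone $\rho$ we write $\rho_\CC$ for its complex span. We write $\Lambda_\rho$ for the saturated isotropic sublattice spanned by the vectors $v$ defining its generators.

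\begin{defn}
A {\em pair} $x=(\rho,\ft)$ consists of a perfect cone $\rho$ and a set of the form $\ft=\exp(\rho_\CC)\tau\cap\HH_g$ with $\tau\in\HH_g$.
\end{defn}

The points of $X_g$ are the $\Gamma$-orbits $[x]$ of pairs. The pairs with $\rho=0$ are the points of $\HH_g$. The space $X_g$ is a normal projective variety, $X_1$ is the $j$-line $\PP^1$, and $X_0$ is a point. We use the following standard properties of the construction.

\begin{enumerate}
\item[(T1)] Let $\sigma$ be standard, and let $\TT_\sigma$ be the corresponding affine embedding of the torus $\Sym_g(\CC)/\Sym_g(\ZZ)$. The pairs whose cone is a face of $\sigma$, taken modulo $\Sym_g(\ZZ)$, form an open subset $U_\sigma\subset\TT_\sigma$. The map $U_\sigma\to X_g$ is holomorphic and open, with discrete fibres.
\item[(T2)] Near $[x]$, the space $X_g$ is the quotient of a neighborhood of $x$ by the stabilizer $\Gamma_x$, which acts on the chart through a finite group. For all pairs $y$ close to $x$ we have $\Gamma_y\subset\Gamma_x$.
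\item[(T3)] The $\Gamma(4)$-orbits of pairs form a finite cover $X_g(4)$ of $X_g$. Its charts, defined with the lattice $4\Sym_g(\ZZ)$, are local isomorphisms. The space of pairs with a given cone is a covering space of the corresponding stratum of $X_g(4)$.
\end{enumerate}

\subsubsection{The Classes $\lambda$ and $D$}

For standard $\sigma$, choose a rational symmetric matrix $T_\sigma$ with $T_\sigma[v]=1$ for every generator $N_v$ of $\sigma$. Then $\ee(m\langle T_\sigma,\tau\rangle)$ is an equation for $mD$ on $U_\sigma$. A local section of $k\lambda-mD$ is thus a holomorphic function $f$ of weight $k$ for which
$$f(\tau)\,\ee(-m\langle T_\sigma,\tau\rangle)$$
extends holomorphically in the charts. The section generates where this extension is not zero.

If $f$ is any function of order at least $m$, modular or not, then the displayed function is holomorphic on all of $U_\sigma$. Indeed, it has no pole along any boundary divisor, and $U_\sigma$ is normal.

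We need one global fact.

\begin{theorem}[\cite{sb:perfect}]\label{ample}
For $a>12$, the class $a\lambda-D$ is ample on $X_g$.
\end{theorem}

\subsubsection{Product Maps}

If two forms have minimum $1$, then the minimal vectors of their orthogonal sum are those of the two summands. So a product of perfect cones is a perfect cone, and a product of pairs is a pair. This gives maps $X_{g_1}\times X_{g_2}\to X_{g_1+g_2}$. They are toric in the charts, and hence holomorphic. Iterating, we obtain
$$\mu_s:X_1^s\times X_{g-s}\longrightarrow X_g.$$
We may take $T_{\sigma_1\times\sigma_2}=T_{\sigma_1}\oplus T_{\sigma_2}$, so $L$ pulls back to the sum of the classes $L$ of the factors. On $X_1$ the discriminant $\Delta$ generates $L$. Therefore
\begin{equation}\label{pullback}
\mu_s^*L \text{ is the pullback of $L$ from } X_{g-s}.
\end{equation}
Let $Z_g\subset X_g$ be the image of $\mu_1$.

\subsection{Elliptic Factors}\label{factors}

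For a unimodular sublattice $\Pi\subset\Lambda$ of rank two, let $\iota_\Pi\in\Gamma$ act as $-1$ on $\Pi$ and as $1$ on $\Pi^\perp$. The fixed locus of $\iota_\Pi$ in $\HH_g$ is the product of the Siegel spaces of $\Pi$ and $\Pi^\perp$. We write $\Pi_i$ for the span of $e_i$ and $f_i$.

\begin{defn}
An {\em elliptic factor} of a pair $x$ is a unimodular sublattice $\Pi$ of rank two with $\iota_\Pi\in\Gamma_x$.
\end{defn}

\begin{lemma}\label{split}
Let $x=(\rho,\ft)$ be a pair.
\begin{enumerate}
\item $\Pi$ is an elliptic factor of $x$ if and only if $x$ is the product of a pair for $\Pi$ and a pair for $\Pi^\perp$.
\item Distinct elliptic factors of $x$ are orthogonal.
\item If $y$ is close to $x$, then every elliptic factor of $y$ is an elliptic factor of $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
A product is clearly fixed by $\iota_\Pi$. Conversely, suppose that $\iota_\Pi$ fixes $x$. It permutes the generators of $\rho$, so it fixes their sum $N$, which is in the relative interior of $\rho$. Thus $N=N_1+N_2$ with $N_1\in\mathfrak{sp}(\Pi_\QQ)$ and $N_2\in\mathfrak{sp}(\Pi^\perp_\QQ)$. Both summands have square zero and are positive semidefinite, so they lie in perfect cones $\rho_1$ and $\rho_2$. The perfect cone $\rho_1\times\rho_2$ contains $N$, and hence has $\rho$ as a face. So $\rho$ is itself a product.

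It follows that $\iota_\Pi$ commutes with $\exp(\rho_\CC)$. It therefore acts on the affine space $\exp(\rho_\CC)\ft$ by a translation. A translation of finite order is trivial, so $\ft$ is fixed pointwise. This proves (1).

For (2), let $\Pi$ and $\Pi'$ be elliptic factors and choose $\tau\in\ft$. For the Hermitian structure that $\tau$ defines on $\Lambda_\RR$, the projections $\epsilon$ and $\epsilon'$ onto $\Pi_\RR$ and $\Pi'_\RR$ are orthogonal projections onto complex lines. Thus $\epsilon\epsilon'$ acts on $\Pi_\RR$ as a real number in $[0,1]$. That number is an integer, since $\epsilon\epsilon'$ preserves $\Pi$. If it is $0$ the factors are orthogonal, and if it is $1$ they are equal.

Part (3) follows from (T2).
\end{proof}

In particular, $[x]$ lies in $Z_g$ exactly when $x$ has an elliptic factor. If $x$ has $s$ elliptic factors, then we may move it by $\Gamma$ so that they are $\Pi_1,\dots,\Pi_s$. It is then a product $x_1\times\dots\times x_s\times x'$, where $x'$ has no elliptic factor. The number $s$ and the point $P'=[x']\in X_{g-s}$ depend only on $P=[x]$.

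\begin{defn}\label{fibre}
With this notation, put $F(P):=\mu_s(X_1^s\times\{P'\})$. A subset of $X_g$ is {\em saturated} if it is a union of sets of this form.
\end{defn}

By Lemma~\ref{split}(2), every product $y_1\times\dots\times y_s\times x'$ has exactly the factors $\Pi_1,\dots,\Pi_s$. So $F(P)$ is the set of all points with the same invariants $(s,P')$ as $P$. These sets are compact and connected, and they partition $X_g$.

\section{Semiampleness}

\subsection{The Main Theorem and Its Consequences}\label{statement}

\begin{theorem}\label{mainthm}
For every $g\ge2$ the class $L=12\lambda-D$ is semiample on $X_g$. More precisely, there is a birational morphism $\phi:X_g\to Y_g$ onto a normal projective variety such that the fibres of $\phi$ are the sets $F(P)$, and a positive multiple of $L$ is the pullback of an ample line bundle.
\end{theorem}

The proof occupies Sections~\ref{big}--\ref{proof}. We first record two consequences. The first removes the $\epsilon$ from Weissauer's theorem.

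\begin{corollary}
For every $g$ there is an $m>0$ such that the Siegel cusp forms of degree $g$, weight $12m$ and order at least $m$ have no common zero in $\HH_g$.
\end{corollary}

These forms are just the sections of $mL$. The number $12$ is optimal, since a form of smaller slope restricts to zero on $\HH_1\times\HH_{g-1}$.

\begin{corollary}
For every $g\ge 2$, the class $12\lambda-\delta_0$ is semiample on $\mgbar$. If $a\ge12b\ge0$, then $a\lambda-bD$ is semiample on $X_g$, and $a\lambda-b\delta_0$ is semiample on $\mgbar$.
\end{corollary}

\begin{proof}
The class $\lambda$ is pulled back from an ample class on the Satake compactification, so every non-negative combination of $\lambda$ and $L$ is semiample. Alexeev and Brunyate proved that the Torelli map extends to a morphism $\mgbar\to X_g$ \cite{alexeev-brunyate}. It pulls $\lambda$ back to $\lambda$ and $D$ back to $\delta_0$.
\end{proof}

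\subsection{Positivity Away from the Product Locus}\label{big}

\begin{proposition}[Shepherd-Barron \cite{sb:exceptional}]\label{bigprop}
If $W\subset X_g$ is an irreducible closed subvariety not contained in $Z_g$, then $L|_W$ is big.
\end{proposition}

We will deduce this from the existence of enough forms of slope less than $12$.

\subsubsection{Forms at an Interior Point}

For $c=(c',c'')\in\QQ^h\times\QQ^h$, let
$$\theta_c(\tau,w)=\sum_{\nu\in\ZZ^h+c'}\ee\big(\tfrac12\tau[\nu]+\nu\cdot(w+c'')\big).$$
For the transformation formulas of these functions see \cite{igusa:theta}.

\begin{lemma}\label{interior}
Let $h>0$, and suppose that $\tau_0\in\HH_h$ has no elliptic factor. Then some cusp form of slope less than $12$ does not vanish at $\tau_0$.
\end{lemma}

\begin{proof}
Let $(A,\Theta)$ be the abelian variety of $\tau_0$. By Raynaud's theorem \cite{raynaud}, the torsion points on $\Theta$ lie in finitely many translates of abelian subvarieties contained in $\Theta$. If one of these were a divisor, it would be a component of $\Theta$. The decomposition theorem \cite[Theorem 4.3.1]{birkenhake-lange} would then give an elliptic factor. So the number $d_N$ of points in $\Theta\cap A[N]$ is $O(N^{2h-4})$. Fix an even $N$ with $d_N<N^{2h-2}$.

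Let $c$ run over $(\frac1N\ZZ/\ZZ)^{2h}$. For $M$ sufficiently divisible, the functions $\theta_c(\tau,0)^M$ are permuted by $\Sp_{2h}(\ZZ)$ in weight $M/2$. Exactly $d_N$ of them vanish at $\tau_0$. Their elementary symmetric function of degree $N^{2h}-d_N$ is therefore a modular form $G$ with $G(\tau_0)\ne0$. Its weight is
$$k=\tfrac M2(N^{2h}-d_N).$$

Let $v\in\ZZ^h$ be primitive, and let $\|\cdot\|$ denote distance to the nearest integer. Every exponent $T$ of $\theta_c(\tau,0)$ satisfies $T[v]\ge\frac12\|c'\cdot v\|^2$. This lower bound is at most $\frac18$. Since $c'\cdot v$ is equidistributed in $\frac1N\ZZ/\ZZ$ and $N$ is even, its mean over $c$ is $\frac1{24}(1+2N^{-2})$. So $G$ has order at least
$$m=M\Big(\frac{N^{2h}+2N^{2h-2}}{24}-\frac{d_N}8\Big).$$
Finally, $12m-k=M(N^{2h-2}-d_N)>0$.
\end{proof}

\subsubsection{Forms at a Boundary Point}

Let $x=(\rho,\ft)$ be a pair. After moving it by $\Gamma$, we may assume that $\Lambda_\rho$ is spanned by $e_{h+1},\dots,e_g$. Put $r=g-h$, which may be zero. Choose a positive definite rational form $T_0$ on $\ZZ^r=\Lambda_\rho$ with minimum $1$, attained at the vectors defining $\rho$. Write
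$$\tau=\begin{pmatrix}\tau_1&z\\ z^t&\tau_2\end{pmatrix},\qquad \tau_1\in\HH_h.$$
The blocks $\tau_1$ and $z$ are constant on $\ft$, and we call $\tau_1$ the {\em abelian part} of $x$. The abelian part can have elliptic factors even if $x$ has none. We may assume that
\begin{equation}\label{blocks}
\tau_1=\diag(t_1,\dots,t_n,\tau_0),
\end{equation}
where $\tau_0\in\HH_{h-n}$ has no elliptic factor.

We also use $t_i$ and $\tau_0$ for the corresponding diagonal blocks of a variable point of $\HH_g$. Let $\cd\subset\HH_g$ be the locus where $\tau_1$ has the block diagonal shape \eqref{blocks}. Let $\Gamma_\cd\subset\Gamma$ consist of the elements that fix $\Lambda_\rho$ pointwise and preserve each of the corresponding summands of $\Lambda_\rho^\perp/\Lambda_\rho$.

\begin{lemma}\label{boundary}
Suppose that $x$ has no elliptic factor. Then there are positive integers $k<12m$ and a holomorphic function $f$ on $\HH_g$, of order at least $m$, with the following properties.
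\begin{enumerate}
\item For each $\gamma\in\Gamma_\cd$, the function $f|_k\gamma$ agrees on $\cd$ with a holomorphic function on $\HH_g$ of order at least $m$.
\item If $\gamma\in\Gamma_\cd\cap\Gamma(4)$, then $f|_k\gamma=f$ on $\cd$.
\item The function $f\cdot\ee(-m\langle T_0,\tau_2\rangle)$ is independent of $\tau_2$ and is not zero on $\ft$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\ell\in\ZZ^r$ put
$$\Theta_\ell(\tau)=\theta_{c}(\tau_1,z\ell)^2\,\ee(\tau_2[\ell]).$$
Here $c$ is a half-integral characteristic, depending on $\ell$, which we choose block by block using the values of $\tau_1$ and $z$ on $\ft$. If $i\le n$ and $(z\ell)_i\notin\ZZ+\ZZ t_i$, we take the odd characteristic in the $i$th block. In each remaining block we take any characteristic whose theta function does not vanish at the given point. Such a characteristic exists because the system $|2\Theta|$ is free. Then $\Theta_\ell$ is not zero on $\ft$.

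Under $\Gamma_\cd$ the function $\Theta_\ell$ transforms with weight $1$, up to an eighth root of unity and a change of characteristic. An odd characteristic in one of the first $n$ blocks remains odd, and $\Gamma(4)$ does not change the characteristic.

For each $i\le n$, some entry of the $i$th row of $z$ lies outside $\ZZ+\ZZ t_i$. Otherwise a unipotent element of $\Gamma_\cd$ would make that row zero, and $x$ would have an elliptic factor. Pair off the vectors of $\{0,1\}^r$ that differ only in the position of that entry. We see that at least half of the $\ell\in\{0,1\}^r$ receive the odd characteristic in the $i$th block.

Choose a rational $\epsilon>0$ so small that $2^r\epsilon\le4$ and
$$S=T_0-\epsilon\sum_{\ell\in\{0,1\}^r}\ell\ell^t$$
is positive definite. If $h>n$, we also require that $12-\frac32 2^r\epsilon$ exceed the slope of the form given by Lemma~\ref{interior}. Write $S=\sum_{\nu=1}^p\ell_\nu\ell_\nu^t$ with $\ell_\nu\in\QQ^r$. For a sufficiently divisible integer $u$, put
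$$m=u^2,\qquad b=\epsilon m,\qquad B=2^rb.$$
There is a modular form $G$ of degree $h-n$, weight $12m-\frac32B$ and order at least $m$ that does not vanish at the given value of $\tau_0$. To get it, multiply a power of the form of Lemma~\ref{interior} by a modular form of the missing weight that is not zero there. If $h=n$, take $G=1$. Now define
$$f(\tau)=G(\tau_0)\prod_{i=1}^n\Delta(t_i)^{m-B/8}\prod_{\ell\in\{0,1\}^r}\Theta_\ell(\tau)^b\prod_{\nu=1}^p\Theta_{u\ell_\nu}(\tau).$$
On $\cd$ this has weight $k=12m-\frac12B+p$, which is less than $12m$ for large $u$. Property (3) holds by construction.

We check that $T[v]\ge m$ for every exponent $T$ of $f$ and every non-zero
$$v=(v_1,v_0,v_2)\in\ZZ^n\oplus\ZZ^{h-n}\oplus\ZZ^r.$$
Each factor of $f$ has positive semidefinite exponents, so we may ignore any of them.
\begin{itemize}
\item If $v_0\neq0$, then $G$ contributes at least $m$.
\item If $v_0=0$ and $v_1=0$, then $T[v]=mT_0[v_2]\ge m$.
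\item If $v_1\cdot v_1\ge2$, then the discriminants contribute at least $2(m-B/8)\ge m$.
\item If $v_0=0$ and $v_1=\pm e_i$, then the discriminants contribute at least $m-B/8$. Counted with multiplicity, at least $B$ of the functions $\theta_c$ have odd characteristic in the $i$th block. Each contributes half the square of an element of $\ZZ+\frac12$, and so at least $\frac18$.
\end{itemize}
The same argument applies after the changes of characteristic made by $\Gamma_\cd$. Replacing $f$ by its eighth power, and $(k,m)$ by $(8k,8m)$, removes the roots of unity and gives (1) and (2).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{bigprop}]
Let $P=[x]$ be a very general point of $W$. Then $x$ has no elliptic factor, and $P$ lies in the stratum that meets $W$ in a dense set. Also, the number $n$ of elliptic factors of its abelian part is the generic one on $W$. Take $k$, $m$ and $f$ from Lemma~\ref{boundary}. We claim that $k\lambda-mD$ has non-negative degree on every irreducible curve in $W$ through $P$.

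Lift such a curve to $X_g(4)$ through the class of $x$, and let $C$ be its normalization. Let $C^\circ\subset C$ be the complement of the finitely many points where the stratum or the number $n$ changes. By (T3), the universal cover of $C^\circ$ maps to the space of pairs with cone $\rho$, and we may assume that the image contains $x$. By Lemma~\ref{split}(3), the $n$ elliptic factors of the abelian part are locally constant. So all these pairs $(\rho,\ft')$ have $\ft'\subset\cd$.

The monodromy lies in $\Gamma(4)$ and preserves $\rho$. It acts on $\Lambda_\rho$ through a finite group, and it permutes the $n$ factors. Both actions are trivial, because they are trivial modulo $4$. Thus the monodromy lies in $\Gamma_\cd\cap\Gamma(4)$. By Lemma~\ref{boundary}(2) and (3), the function $f$ defines a non-zero holomorphic section of $k\lambda-mD$ on $C^\circ$.

This section has no pole at a point of $C\setminus C^\circ$. Indeed, a branch of the lifted curve near such a point converges to a pair whose cone $\sigma$ has $\rho$ as a face. Modulo the span of $\rho$, the logarithm of the local monodromy is a combination of all the generators of $\sigma$ with positive coefficients. So on $\Lambda_\rho^\perp/\Lambda_\rho$ its image spans $\Lambda_\sigma/\Lambda_\rho$ over $\QQ$. Since the monodromy preserves the blocks, $\Lambda_\sigma/\Lambda_\rho$ is a direct sum of isotropic sublattices of the blocks. Hence there is a $\gamma\in\Gamma_\cd$ with $\gamma\Lambda_\sigma\subset\ZZ^g$, and then $\gamma\sigma$ is standard. In the chart of $\gamma\sigma$ the section is given by $f|_k\gamma^{-1}$ on $\cd$. By Lemma~\ref{boundary}(1), it is the restriction of a section that is holomorphic on the whole chart. This proves the claim.

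A divisor on a smooth projective variety is pseudo-effective if it has non-negative degree on every covering family of curves \cite{bdpp}. Since $P$ is very general, $k\lambda-mD$ is pseudo-effective on a resolution of $W$. Because $k<12m$, the class $L$ is a positive combination of $k\lambda-mD$ and $13\lambda-D$. The latter is ample by Theorem~\ref{ample}, so $L|_W$ is big.
\end{proof}

\subsection{Neighborhoods of the Fibres}\label{nbhd}

The following proposition is the main step.

\begin{proposition}\label{local}
Each set $F(P)$ has a saturated open neighborhood $U\subset X_g$, in the analytic topology, with the following properties.
\begin{enumerate}
\item A positive multiple of $L$ is trivial on $U$.
\item There is a holomorphic map $p$ from $U$ to an affine variety whose non-empty fibres are exactly the sets $F(Q)$, for $Q\in U$.
\end{enumerate}
\end{proposition}

Throughout this section, $s$ and $P'=[x']$ are as in Definition~\ref{fibre}, and $h=g-s$. We assume that the cone $\rho'$ of $x'$ is standard. Let $V\subset U_{\rho'}$ be a neighborhood of $x'$ containing no other point over $P'$.

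\subsubsection{Linearizing the Modular Action}

Let $E_2$, $E_4$ and $E_6$ be the Eisenstein series with constant term $1$, and put $\kappa=\frac{\pi i}6E_2$. For $\gamma\in\SL_2(\ZZ)$ and $j=\gamma_{21}t+\gamma_{22}$, we have
\begin{equation}\label{etwo}
\kappa(\gamma t)=j^2\kappa(t)+\gamma_{21}j.
\end{equation}

Let $R$ be the vector space of pairs of matrices $(a,b)$, where $a$ is symmetric of size $s$ with zero diagonal, and $b$ has size $s\times h$. For $t\in\HH_1^s$, regarded as a diagonal matrix, put $K=\diag(\kappa(t_1),\dots,\kappa(t_s))$. When $1+Ka$ is invertible and $\tau'\in\HH_h$, define
\begin{equation}\label{coords}
\tau(t,a,b,\tau')=\begin{pmatrix} t+a(1+Ka)^{-1}&(1+aK)^{-1}b\\[2pt] b^t(1+Ka)^{-1}&\tau'-b^t(1+Ka)^{-1}Kb\end{pmatrix}.
\end{equation}
We embed $\SL_2(\ZZ)^s$ in $\Gamma$ by letting it act on $\Pi_1,\dots,\Pi_s$.

\begin{lemma}\label{linear}
Let $\gamma\in\SL_2(\ZZ)^s$ have factors of automorphy $j_1,\dots,j_s$ at $t$, and put $J=\diag(j_1,\dots,j_s)$. If $\tau=\tau(t,a,b,\tau')$ lies in $\HH_g$, then
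$$\gamma\tau=\tau(\gamma t,\,J^{-1}aJ^{-1},\,J^{-1}b,\,\tau').$$
Under the same substitution, the function
$$\delta(t,a)=\det(1+Ka)^{12}\prod_{i=1}^s\Delta(t_i)$$
is multiplied by $j(\gamma,\tau)^{12}$.
\end{lemma}

\begin{proof}
Consider the basis
$$\omega_i(t)=t_ie_i+f_i,\qquad \eta_i(t)=e_i+\kappa(t_i)\omega_i(t)$$
of $\Pi_i\otimes\CC$. We have $\gamma\omega_i(t)=j_i\omega_i(\gamma t)$ and $\gamma e_i=j_i^{-1}e_i+(\gamma_i)_{21}\omega_i(\gamma t)$. Together with \eqref{etwo}, these give $\gamma\eta_i(t)=j_i^{-1}\eta_i(\gamma t)$.

Let $\Omega$ be the $2g\times g$ matrix whose columns are
\begin{align*}
&\omega_i+\sum_k a_{ik}\eta_k+\sum_l b_{il}e_{s+l}&&(1\le i\le s),\\
&f_{s+l}+\sum_i b_{il}\eta_i+\sum_k\tau'_{kl}e_{s+k}&&(1\le l\le h).
\end{align*}
Its lower half is
$$M=\begin{pmatrix}1+Ka&Kb\\0&1\end{pmatrix},$$
and its upper half is
$$\begin{pmatrix}t&0\\0&0\end{pmatrix}M+\begin{pmatrix}a&b\\b^t&\tau'\end{pmatrix}.$$
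Thus $\Omega=\binom{\tau}{1}M$, with $\tau$ given by \eqref{coords}.

Let $\Omega^\gamma$ and $M^\gamma$ be the matrices obtained by the substitution in the statement. The rules for $\omega_i$ and $\eta_i$ say that $\gamma\Omega=\Omega^\gamma J$. Comparing column spans proves the first assertion. Comparing the determinants of the lower halves gives
$$j(\gamma,\tau)\det M=j_1\cdots j_s\det M^\gamma.$$
This proves the second assertion, since $\Delta$ has weight $12$.
\end{proof}

\subsubsection{The Local Model}

Give the $i$th factor of $(\CC^2)^s$ the coordinates $(\alpha_i,\beta_i)$. Let $u\in(\CC^*)^s$ act on $(\CC^2)^s\times R$ by
$$\alpha_i\mapsto u_i^4\alpha_i,\qquad \beta_i\mapsto u_i^6\beta_i,\qquad a_{ik}\mapsto u_i^{-1}u_k^{-1}a_{ik},\qquad b_{il}\mapsto u_i^{-1}b_{il}.$$
For the character $u_1\cdots u_s$ the semistable locus is $(\CC^2\setminus0)^s\times R$, and all stabilizers there are finite. Let $\cn$ be the geometric quotient of this locus, and let $\cn_0$ be the affine quotient of the whole space. Both are normal, and the natural morphism
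$$\pi:\cn\longrightarrow\cn_0$$
is projective. For $y\in\cn$, let $I(y)$ be the set of $i\le s$ for which the $i$th row of $(a,b)$ is zero.

\begin{lemma}\label{modelfibre}
The fibre of $\pi$ through $y$ is obtained by letting $(\alpha_i,\beta_i)$ vary for $i\in I(y)$, and keeping all other coordinates fixed.
\end{lemma}

\begin{proof}
Choose a representative of $y$, and let $y^0$ be obtained from it by setting $(\alpha_i,\beta_i)=0$ for $i\in I(y)$. Letting $u_i\to0$ for these $i$ shows that $y^0$ is in the closure of the orbit of $y$.

The orbit of $y^0$ is closed. To see this, note that only the $u_i$ with $i\notin I(y)$ move it, and suppose that $uy^0$ stays bounded. Each such $|u_i|$ is bounded above, because $(\alpha_i,\beta_i)\ne0$. It is then also bounded away from zero, because the $i$th row of $(a,b)$ has a non-zero entry.

Points of $\cn_0$ correspond to closed orbits. So $\pi(y_1)=\pi(y_2)$ if and only if $y_1^0$ and $y_2^0$ lie in the same orbit, which is the assertion.
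\end{proof}

We also write $\pi$ for the proper map $\cn\times V\to\cn_0\times V$. One of its fibres is
$$\widetilde F=\{a=b=0\}\times\{x'\}\cong X_1^s.$$

\subsubsection{Comparison with $X_g$}

\begin{lemma}\label{compare}
There are an open neighborhood $\widetilde U_0$ of $\widetilde F$ in $\cn\times V$, which is a union of fibres of $\pi$, and a holomorphic map $\Psi:\widetilde U_0\to X_g$ with the following properties.
\begin{enumerate}
\item $\Psi$ is open and has discrete fibres.
\item $\Psi$ maps the fibre of $\pi$ through $y$ onto $F(\Psi(y))$.
\item $\Psi^{-1}(F(P))=\widetilde F$.
\item A positive multiple of $\Psi^*L$ is trivial.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\DD$ be the unit disc and put $q_i=\ee(t_i)$. The Eisenstein series are holomorphic functions on all of $\DD$. Setting $(\alpha_i,\beta_i)=(E_4(q_i),E_6(q_i))$ defines an open surjective map
$$\chi:\DD^s\times R\times V\longrightarrow\cn\times V.$$
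Two points with all $q_i\ne0$ have the same image exactly when they differ by one of the substitutions of Lemma~\ref{linear}. This is the usual classification of lattices in $\CC$ by their Weierstrass invariants.

{\em Construction of $\Psi$.} Formula \eqref{coords} has the shape
$$\tau=\diag(t,\tau')+\xi(q,a,b),$$
where $\xi$ is holomorphic wherever $\det(1+Ka)\neq0$, including at points with $q_i=0$. Moreover,
\begin{equation}\label{firstorder}
\xi=\begin{pmatrix}a&b\\b^t&0\end{pmatrix}+\text{terms of order at least two in }(a,b).
\end{equation}
Let $\sigma$ be the perfect cone generated by $N_{e_1},\dots,N_{e_s}$ and $\rho'$. The variety $\TT_\sigma$ is the product of $\CC^s$, a torus corresponding to the entries of $(a,b)$, and $\TT_{\rho'}$. For $y'\in V$, let $\psi(q,a,b,y')\in\TT_\sigma$ be the translate of $(q,1,y')$ by the element of the big torus defined by $\xi(q,a,b)$. Then $\psi$ is a holomorphic extension of \eqref{coords}. The set $E=\psi^{-1}(U_\sigma)$ is open and contains $\DD^s\times\{0\}\times V$.

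Consider the composite $E\to U_\sigma\to X_g$. By Lemma~\ref{linear}, it is constant on the fibres of $\chi$ over the dense open set where all $q_i\ne 0$ and $y'$ is an interior point. Since $\chi$ is open, it is constant on all fibres by continuity. So it descends to a continuous map $\Psi:\chi(E)\to X_g$, which is holomorphic because $\cn\times V$ is normal. On the locus $a=b=0$ this map is given by $\mu_s$.

{\em Local structure.} By \eqref{firstorder} and the inverse function theorem, the first two components of $\psi$ give a local isomorphism in the variables $(q,a,b)$ at each point with $a=b=0$. The third component is a translate of $y'$ by an amount depending only on $(q,a,b)$. Thus $\psi$ is a local isomorphism at each point $(q,0,0,x')$. By (T1), property (1) holds near $\widetilde F$.

The pair $\psi(q,0,0,x')$ has exactly the elliptic factors $\Pi_1,\dots,\Pi_s$. By Lemma~\ref{split}(3), nearby pairs have no others. Also, $\psi$ carries the change of sign of the $i$th row of $(a,b)$, together with the $i$th column of $a$, to the involution $\iota_{\Pi_i}$. Being a local isomorphism, it identifies their fixed loci near the given point. So for $y$ near $\widetilde F$,
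\begin{equation}\label{count}
\Psi(y)\text{ has exactly }|I(y)|\text{ elliptic factors.}
\end{equation}
Since $\pi$ is proper, we can choose a neighborhood $\widetilde U_0$ of $\widetilde F$, which is a union of fibres of $\pi$, on which (1) and \eqref{count} hold.

{\em Fibres.} Suppose that the rows of $(a,b)$ indexed by $I=I(y)$ vanish. Then \eqref{coords} is the direct sum of the entries $t_i$, for $i\in I$, and a matrix that does not depend on these entries. By Lemma~\ref{modelfibre}, the fibre through $y$ is therefore mapped onto $\mu_{|I|}(X_1^{|I|}\times\{Q'\})$ for some point $Q'$. By \eqref{count}, $Q'$ has no elliptic factor. This proves (2).

If $\Psi(y)\in F(P)$, then \eqref{count} forces $a=b=0$. The component of $y$ in $V$ must then lie over $P'$, and so it is $x'$. This proves (3).

{\em Trivialization.} Consider the function
$$\delta(t,a)^m\,\ee(m\langle T_{\rho'},\tau'\rangle).$$
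We may take $T_\sigma=1_s\oplus T_{\rho'}$. Dividing the function by the equation $\ee(m\langle T_\sigma,\tau\rangle)$ of $mD$ leaves
$$\det(1+Ka)^{12m}\,\ee(-m\langle T_\sigma,\xi\rangle)\prod_{i=1}^s\big(\Delta(q_i)/q_i\big)^m,$$
which is holomorphic and nowhere zero on $E$. So the function generates the pullback of $mL$ to $E$. By Lemma~\ref{linear} it has weight $12m$ under $\SL_2(\ZZ)^s$. It therefore descends along $\chi$, just as $\Psi$ did, and gives a generator of $\Psi^*(mL)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{local}]
Choose a relatively compact open neighborhood $O$ of the point $\pi(\widetilde F)$ in $\cn_0\times V$, with $\pi^{-1}(\overline O)\subset\widetilde U_0$. By Lemma~\ref{compare}, the set
$$\Psi(\pi^{-1}(O))\setminus\Psi(\pi^{-1}(\partial O))$$
is open and saturated, and it contains $F(P)$. Let $U$ be its connected component containing $F(P)$, which is again saturated. Put $\widetilde U=\Psi^{-1}(U)\cap\pi^{-1}(O)$. Then $\Psi:\widetilde U\to U$ is proper, open and surjective, with discrete fibres. It is thus a finite branched covering of normal spaces, say of degree $d$.

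The norm of a generator of $\Psi^*(mL)$ is a generator of $dmL$ on $U$. This proves (1).

Embed the affine variety $\cn_0\times\TT_{\rho'}$ in some $\CC^N$. For $Q\in U$, let $p(Q)$ be the image under $\pi$ of the cycle $\Psi^{-1}(Q)\subset\widetilde U$, counted with multiplicities. Since $U$ is normal, $p$ is a holomorphic map to the $d$th symmetric power of $\CC^N$, which is affine. It is constant on each compact connected analytic set $F(Q)$.

Conversely, suppose that $p(Q_1)=p(Q_2)$. Then some preimage of $Q_1$ and some preimage of $Q_2$ lie in the same fibre of $\pi$. By Lemma~\ref{compare}(2), $F(Q_1)=F(Q_2)$. This proves (2).
\end{proof}

\subsection{Proof of the Main Theorem}\label{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
Let $\phi:X_g\to Y_g$ be the topological quotient by the partition into the sets $F(P)$. Give $Y_g$ the sheaf of rings $\phi_*\co_{X_g}$.

We first show that $Y_g$ is a complex space. Take $U$ and $p$ as in Proposition~\ref{local}. Let $U_1$ be any open neighborhood of $F(P)$ that is relatively compact in $U$, and let $O$ be the complement of $p(\partial U_1)$. Then $U_2=U_1\cap p^{-1}(O)$ contains $F(P)$, and $p:U_2\to O$ is proper. The set $U_2$ is saturated, because the fibres of $p$ over $O$ are connected and do not meet $\partial U_1$.

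Thus each $F(P)$ has arbitrarily small saturated neighborhoods, so $Y_g$ is Hausdorff. Moreover, the Stein factorization of $p|_{U_2}$ identifies the ringed space $\phi(U_2)$ with a normal complex space. So $Y_g$ is a compact normal complex space, and $\phi$ is holomorphic. As $\phi$ is an isomorphism outside $Z_g$, the space $Y_g$ is Moishezon. It is therefore a proper algebraic space \cite[Theorem 7.3]{artin}.

By compactness and Proposition~\ref{local}(1), there is one $m>0$ such that $mL$ is trivial on the preimages of the members of an open cover of $Y_g$. Hence $H=\phi_*\co(mL)$ is a line bundle, and $\phi^*H\cong\co(mL)$.

We claim that $H$ is big on every irreducible closed subspace $W\subset Y_g$ of positive dimension. Choose an irreducible subvariety $W_1\subset X_g$ that maps generically finitely onto $W$. Let $s\geq0$ be the largest integer for which $W_1$ lies in the image of $\mu_s$. Choose an irreducible $W_2\subset X_1^s\times X_{g-s}$ that maps generically finitely onto $W_1$, and let $W_3$ be its projection to $X_{g-s}$.

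The map $\phi\mu_s$ is constant on the fibres of the projection, so $W_2\to W_3$ is generically finite. By the choice of $s$, the variety $W_3$ is not contained in $Z_{g-s}$. Proposition~\ref{bigprop} shows that $L$ is big on $W_3$. By \eqref{pullback}, the pullback of $H$ to $W_2$ is big, and the claim follows.

Applied to curves, the claim shows that $H$ is nef. So $H|_W$ is nef and big, and $H^{\dim W}\cdot W>0$, for every $W$. This is the Nakai--Moishezon criterion, which holds on proper algebraic spaces \cite[Theorem 3.11]{kollar}. Hence $H$ is ample and $Y_g$ is projective.
\end{proof}

\section{Examples}\label{examples}

\subsection{Genus $2$}

The modular forms of degree two and even weight form a polynomial ring $\CC[E_4,E_6,\chi_{10},\chi_{12}]$ \cite{igusa:two}. The generators have orders $0,0,1,1$, and their leading Fourier--Jacobi coefficients are algebraically independent. So $H^0(X_2,mL)$ is spanned by the monomials $E_4^iE_6^j\chi_{10}^k\chi_{12}^l$ of weight $12m$ with $k+l\ge m$. For a monomial of weight $12m$ we have
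$$k-2i-3j=6(k+l-m).$$
It follows that the section ring of $L$ is freely generated by
$$\chi_{12},\qquad E_4\chi_{10}^2,\qquad E_6\chi_{10}^3,\qquad \chi_{10}^6,$$
in degrees $1,2,3,5$. Thus $Y_2=\PP(1,2,3,5)$, the classical moduli space of semistable binary sextics. The map $\phi$ contracts the divisor $Z_2$ to a point.

\subsection{General genus, one elliptic factor}

For $g\ge3$ the locus $Z_g$ has codimension $g-1$, so $\phi$ is a small contraction. At a general point of $Z_g$ we have $s=1$. Up to a finite map and a smooth factor, $\phi$ is then the map $\cn\to\cn_0$ for the action of $\CC^*$ on $\CC^{g+1}$ with weights
$$(4,\,6,\,\underbrace{-1,\dots,-1}_{g-1}).$$
The weights add up to $11-g$. This matches the formula
$$(g+1)\lambda-D=L+(g-11)\lambda$$
for the canonical class. That class is negative on the contracted curves for $g<11$, trivial for $g=11$, and positive for $g>11$. The morphism $\cn\to\cn_0$ exists whatever the sign may be, which is why the argument does not depend on the genus.

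\section*{Conclusion}

In characteristic zero, both edges of the nef cone of the perfect cone compactification are semiample in every genus. Together with Shepherd-Barron's theorem in positive characteristic, this shows that $12\lambda-D$ is semiample over every field. The second edge defines a projective variety $Y_g$, in which two points of $X_g$ are identified exactly when they agree after their elliptic factors are removed.

The proof ends with the Nakai--Moishezon criterion, so it gives no bound for the least $m$ such that $m(12\lambda-D)$ is free. It would be interesting to know how this number grows with $g$, and to write down the cusp forms explicitly.

\end{document}
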